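\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{otherthm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ergodicity without Center Bunching]
{Accessibility Implies Ergodicity for Smooth Partially Hyperbolic Diffeomorphisms}
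\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every accessible, volume-preserving, partially hyperbolic $C^\infty$ diffeomorphism is ergodic and has the Kolmogorov property. Nothing is assumed about bunching, Lyapunov exponents or the dimension of the center. The proof constructs a nilpotent model for the strong foliations at almost every point. One step uses a measure rigidity theorem of Brown, Eskin, Filip and Rodriguez Hertz.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Accessibility and Ergodicity}

Let $M$ be a closed connected manifold of dimension $d$, and let $m$ be a smooth volume of total mass $1$. A diffeomorphism $f$ is \emph{partially hyperbolic} if it preserves a splitting $TM=E^u\oplus E^c\oplus E^s$ into nonzero bundles such that, for some Riemannian metric and all unit vectors $v^*\in E^*$ based at a common point,
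$$
\|Df\,v^s\|<\min(1,\|Df\,v^c\|),\qquad \max(1,\|Df\,v^c\|)<\|Df\,v^u\|.
$$
The bundles $E^u$ and $E^s$ are tangent to foliations $\cW^u$ and $\cW^s$. An \emph{$su$-path} is a finite concatenation of arcs in their leaves, called \emph{legs}. The map $f$ is \emph{accessible} if any two points are joined by an $su$-path.

\begin{thm}\label{t.main}
Every accessible partially hyperbolic $C^\infty$ diffeomorphism that preserves $m$ is ergodic, and is a $K$-system.
\end{thm}

That accessibility implies ergodicity is one of the two conjectures into which Pugh and Shub \cite{PS} divided their program on stable ergodicity. The earlier results need a further hypothesis:
\begin{itemize}
\item Burns and Wilkinson \cite{BW} proved it for center bunched maps. These include all maps with one-dimensional center, for which see also \cite{RRU}.
\item Burns, Dolgopyat and Pesin \cite{BDP} proved it when the center exponents are all negative on a set of positive volume.
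\item Avila, Bochi and Wilkinson \cite{ABW} proved it when almost every point is nonuniformly center bunched and almost every pair of points is joined by a path with bunched corners. They left open whether the condition on the corners is needed.
\item Burns, F.~and J.~Rodriguez Hertz, Ures and Wilkinson have announced it on a $C^r$ open and dense set of stably accessible maps, $r>2$; see the account in \cite{RH}. The $C^1$ density of stable ergodicity is due to Avila, Crovisier and Wilkinson \cite{ACW}.
\end{itemize}
Theorem~\ref{t.main} removes these hypotheses for smooth maps. The conjecture was posed for $C^2$ maps and for essential accessibility, and we do not prove it in that generality.

\subsection{Local Models}

Center bunching makes holonomies Lipschitz in the center direction, so that density points can be carried along any $su$-path. Without it, the holonomies may be only H\"older, and the corners of a path may have any asymptotic behavior. We therefore carry a stronger property, density to infinite order, which H\"older maps preserve. The task is to find one point that has it.

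Such a point is supplied by our second result, Theorem~\ref{t.local}. Near almost every point, the sets reached by short $su$-paths are essentially boxes in suitable smooth coordinates, and a bi essentially saturated set is equidistributed in each box. The error is small \emph{relative to the measure of the set}. The plan of comparing densities at successive scales, in neighborhoods adapted to the exponents, also appears in the announcement described in \cite{RH}.

\subsection{Outline of the Proof}

The bundle $E^s$ is usually not smooth along $\cW^u$. We consider its \emph{hull}, the smallest bundle that contains its Pl\"ucker line and is smooth along $\cW^u$. This is a relative of the templates of \cite{TZ,EPZ}. We show:
\begin{itemize}
\item[(a)] Hulls, though only measurable, satisfy polynomial tail bounds. The argument is in the spirit of Yomdin \cite{Yo}.
\item[(b)] As a result, a relation that holds to infinite order along typical $su$-paths holds along all of them. With a dimension count like that of Bombieri and Pila \cite{BoP}, accessibility then forces typical short paths to spread in all $d$ dimensions.
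\item[(c)] The hull of $E^s$ has a Taylor expansion on $M$ at almost every point. For the hull along Pesin unstable manifolds this follows by interpolation, as in Journ\'e's lemma \cite{Jo}. The two hulls coincide by (b) and the theorem of Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR}.
\end{itemize}
Thus all short legs near a typical point are trajectories of finitely many smooth vector fields, driven by linearly independent H\"older controls. The nilpotent approximation of these fields gives Theorem~\ref{t.local}.

The preprint \cite{BEFR} is the one deep input beyond Pesin theory and normal forms. We state what we use as Theorem~\ref{t.BEFR}. It is not needed if the center exponents vanish almost everywhere.

\subsection{An Application}

By Dolgopyat and Wilkinson \cite{DW}, accessibility holds on a $C^1$ open and dense set of partially hyperbolic symplectomorphisms. Every $C^\infty$ map in that set is therefore a $K$-system. For smooth maps, this answers Question~1 of \cite{ABW}.

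\subsection{Questions}

Our arguments use jets of unbounded order.

\begin{question}
Does Theorem~\ref{t.main} hold for $C^2$ maps?
\end{question}

\begin{question}
Does essential accessibility suffice for smooth maps?
\end{question}

\subsection{Organization of the Paper}

Section~\ref{s.boxes} states Theorem~\ref{t.local} and deduces Theorem~\ref{t.main}. Steps (a) and (b) occupy Sections~\ref{s.hulls} and~\ref{s.paths}, and step (c) occupies Sections~\ref{s.taylor} and~\ref{s.weak}. Theorem~\ref{t.local} is proved in Section~\ref{s.model}. Unless stated otherwise, $f$ is as in Theorem~\ref{t.main}.

\section{Boxes and the Proof of Theorem~\ref{t.main}}\label{s.boxes}

\subsection{The Local Theorem}

A measurable set is \emph{bi essentially saturated} if it agrees mod $0$ with a union of $\cW^s$-leaves and also with a union of $\cW^u$-leaves. A stable leg has \emph{level $n$} if its image under $f^{-\lfloor n\rfloor}$ has length at most $1$. For unstable legs use $f^{\lfloor n\rfloor}$. Let $\cA_k^n(x)$ be the set of points reached from $x$ by at most $k$ legs of level $n$.

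Given coordinates $y_1,\dots,y_d$ centered at $x$ and weights $w_j>0$, put
$$B_n(x)=\{|y_j|\le e^{-w_jn}\text{ for all }j\}.$$
We call $e^{w_jn}y_j$ the \emph{rescaled coordinates}, and write $\|g\|_n$ for the Lipschitz constant of a function $g$ in them.

\begin{thm}\label{t.local}
For almost every $x$ there are smooth coordinates, weights, $\theta>0$ and $k\ge1$ such that the following holds for all small $\eps>0$, all $k'$, and all large $n$.
\begin{enumerate}
\item $B_{(1+\eps)n}(x)\subset\cA^n_k(x)$ and $\cA^n_{k'}(x)\subset B_{(1-\eps)n}(x)$.
\item If $Z$ is bi essentially saturated, $g$ is supported in $B_n(x)$ and $\int g\,dm=0$, then
$$\Big|\int_Z g\,dm\Big|\le e^{-\theta n}\,\|g\|_n\; m\big(Z\cap B_{(1-\eps)n}(x)\big).$$
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem~\ref{t.main}}

By \cite[\S5]{BW} it suffices to show that a bi essentially saturated set $Z$ with $m(Z)<1$ is null.

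\medskip\noindent\textbf{Step 1.}
Fix a smooth $\chi:\R^d\to[0,1]$, supported in the unit cube and equal to $1$ near $0$. Let $\chi_{x,n}$ be this function in the rescaled coordinates, and let $\phi_n=\int_Z\chi_{x,n}\big/\int\chi_{x,n}$. Apply (2) to the difference of two consecutive normalized bumps. For small $\eps$ and large $n$ we get
\begin{equation}\label{e.chain}
|\phi_{n+1}-\phi_n|\le e^{-\theta n/2}\sup\{\phi_j: j\ge(1-2\eps)n\}.
\end{equation}
So $\phi_n$ converges exponentially to a limit $\phi(x)$. Using (2) again,
\begin{equation}\label{e.equi}
\Big|\int_Zg-\phi(x)\int g\Big|\le e^{-\theta n/3}\|g\|_n\,m(B_n(x))\quad\text{for $g$ supported in $B_n(x)$.}
\end{equation}

Suppose $\phi(x)=0$. Then $S_n=\sup_{j\ge n}\phi_j$ satisfies $S_n\le Ce^{-\theta n/2}S_{(1-2\eps)n}$ by \eqref{e.chain}, so it decays at exponential rate at least $\theta/(4\eps)$. As $\eps$ is arbitrary,
\begin{equation}\label{e.flat}
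m(Z\cap B(x,\rho))=O(\rho^N)\quad\text{for every }N.
\end{equation}
Two points on a leg have neighborhoods related by a homeomorphism that slides along the leaves, is bi-H\"older \cite{PSW}, and has Jacobian bounded above and below. This map preserves $Z$ mod $0$. By accessibility, \eqref{e.flat} holds at every point of $M$, and so $m(Z)=0$.

\medskip\noindent\textbf{Step 2.}
It remains to exclude that $\phi>0$ almost everywhere. Assume this, and take a compact set $K\subset M\smallsetminus Z$ of positive measure. Choose $E\subset K$ of positive outer measure on which $\phi\ge c>0$, on which $\theta$ and $k$ can be taken constant, and on which the weights are bounded above and below. Fix a small $\eps$. After shrinking $E$, the bounds on the coordinates and the thresholds for $n$ used below are uniform.

Take a maximal family of points $x_1,x_2,\dots$ of $E$ with disjoint boxes $B_{(1+\eps)n}(x_a)$. By (1), the boxes $B_{(1-\eps)n}(x_a)$ cover $E$. Put $n'=\lfloor(1-2\eps)n\rfloor$, $\chi_a=\chi_{x_a,n'}$, and
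$$g_a=\max_{b\le a}\chi_b-\max_{b<a}\chi_b .$$
Then $0\le g_a\le\chi_a$, and $\sum g_a$ is at most $1$ and equals $1$ on $E$.

If $B_{n'}(x_a)$ meets $B_{n'}(x_b)$, then (1), with $k'=3k$, gives $B_{n'}(x_a)\subset B_{(1-5\eps)n}(x_b)$. So the rescaled coordinates at $x_b$ are bounded by $e^{C\eps n}$ on $B_{n'}(x_a)$. Up to a $C^1$ bounded Taylor remainder, they are polynomials of bounded degree in the rescaled coordinates at $x_a$. Hence their derivatives obey the same bound, and $\|g_a\|_{n'}\le e^{C\eps n}$. By disjointness, $\sum m(B_{n'}(x_a))\le e^{C\eps n}$. Here $C$ does not depend on $\eps$. Summing \eqref{e.equi} gives
$$\int_Z\sum g_a\ge c\int\sum g_a-o(1)\ge c\,m^*(E)-o(1).$$
But the supports of the $g_a$ lie in neighborhoods shrinking to $K$, so the left side tends to $0$. This is a contradiction. \qed

\section{Hulls}\label{s.hulls}

\subsection{Conventions}

We use standard Pesin theory \cite{BP,LY}. Write $\cW^\pm$ for the Pesin unstable and stable laminations. Write $E^+$ and $E^{\le0}$ for the sums of the Oseledets spaces with positive and with nonpositive exponents. The letter $\mu$ denotes a typical ergodic component of $m$. Its conditional measures along $\cW^u$, $\cW^s$ and $\cW^\pm$ are those of $m$. We fix a H\"older exponent $\theta_0\le1$ for the strong bundles, foliations and conditional densities.

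A \emph{Lusin set} is a compact set on which the countably many measurable objects in use are continuous, and the almost sure estimates in use are uniform. Such sets exhaust the measure. The visits of a typical orbit to one of them have gaps $o(n)$ near time $n$. We write $e^{o(n)}$ for a factor that is eventually below $e^{\eps n}$, where $\eps$ may be chosen after all other parameters. An event holds \emph{with high probability} (whp) if its probability tends to $1$ as $n\to\infty$.

Lyapunov charts give locally invariant center-stable disks $\cC(y)$ tangent to $E^{\le0}(y)$, of any finite smoothness $r$. Fix $c,T>0$, and let $y$ lie in a Lusin set or be the $n$-th preimage of such a point. On the $e^{-cn}$-ball of $\cC(y)$, the maps $f^j$, $0\le j\le Tn$, take values in $\cC(f^jy)$ and have $C^r$ norm $e^{o(n)}$. Conversely, a point that stays $e^{-cn}$-close to the orbit of $y$ for $Tn$ steps lies within $e^{-\lambda Tn}$ of $\cC(y)$, for any $\lambda$ below the positive exponents.

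Fix an increasing measurable partition subordinate to $\cW^+$. For an invariant sublamination $\cU$ of $\cW^+$, let $\cU_0(x)$ be the intersection of $\cU(x)$ with the atom of $x$. The sets $\cU_n(x)=f^{-n}\cU_0(f^nx)$ are the \emph{plaques}, and they carry the conditional probabilities. Stable plaques are defined with $f^{-1}$. By martingale convergence, a measurable set has density tending to $1$ in the plaques of almost all of its points.

A \emph{linear extension} is a smooth vector bundle $\cE$ with a smooth automorphism covering $f$. We denote all induced actions by $f_*$. Let $\Lambda(\cE)\ge1$ exceed the uniform exponential growth rates of $f_*^{\pm n}$. For the bundle of $N$-jets of a fixed $\cE$ one can take $\Lambda=O(N+1)$.

\subsection{Sampling}

Let $F\subset\cE$ be an invariant measurable subbundle. The first lemma holds for any ergodic measure of any smooth diffeomorphism of a closed manifold.

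\begin{lemma}\label{l.poly}
Given $A>0$, there are an integer $r$, a finite measurable function $C$, and finite-dimensional spaces $\cV(x)$ of sections of $F^*$ over $\cU(x)$, with the following properties.
\begin{enumerate}
\item $\cV$ is equivariant, depends only on the leaf, and is a subquotient of the $r$-jet bundle of $\cE^*$. Its elements are bounded on plaques.
\item Each nonzero element of $\cV(x)$ is nonzero almost everywhere on the leaf.
\item Each $C^r$ section $\eta$ of $\cE^*$ determines linearly an element $\bar\eta\in\cV(x)$ with
$$|f^n_*(\eta|_F-\bar\eta)|\le C(x)C(f^nx)\,e^{-An}\|\eta\|_{C^r}\quad\text{on }\cU_0(f^nx),\quad n\ge0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We use normal forms \cite{KS}. Almost every unstable manifold has smooth coordinates, weighted by the exponents, in which the dynamics is a weighted homogeneous polynomial map. The polynomials of weighted degree at most a given number form a space that depends only on the leaf.

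Multiply the action on $\cE$ by a constant so that its exponents become positive. The unstable manifolds of the zero section in $\mathbb P(\cE\oplus\R)$ are then the total spaces $\cE|_{\cW^+(x)}$. Take the polynomials on them of weighted degree at most $A'$, and differentiate along the fibers at the zero section. This gives an equivariant space $\cP(x)$ of smooth sections of $\cE^*$ over $\cW^+(x)$, which injects into the jets of high order at $x$. Truncating the Taylor series of $\eta$ at weight $A'$ gives $\eta^x\in\cP(x)$. A coordinate of weight $\lambda$ has size $e^{-\lambda n+o(n)}$ on $\cW^+_n(x)$. So for large $A'$ and $r$, the section $f^n_*(\eta-\eta^x)$ obeys the bound in (3). It does so in any prescribed $C^j$ norm, on the unit neighborhood of the plaque.

For $y\in\cU_0(x)$ let $K(y)\subset\cP(x)$ consist of the sections that annihilate $F(y)$. Choose a subspace of maximal dimension contained in $K(y)$ for a set of $y$ of positive measure, remove that set, and continue to exhaustion. We obtain a countable partition and subspaces $K_i$ with this property: on the $i$-th piece $K_i\subset K(y)$, and no vector outside $K_i$ belongs to $K(y)$ with positive probability. The property determines the function $y\mapsto K_i$ almost everywhere, so that function is equivariant. Its level set through $x$ has density tending to $1$ in $\cU_n(x)$. By invariance of the measure, it has full measure in $\cU_0(x)$. Call its value $\cP^0(x)$, and take $\cV=\cP/\cP^0$.
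\end{proof}

Compactness of the unit sphere of $\cV(x)$ makes (2) quantitative. For each $\delta>0$ there is a finite measurable $C_\delta$ such that every $v\in\cV(x)$ satisfies
\begin{equation}\label{e.anti}
\|v\|\le C_\delta(x)\,|v(y)|\quad\text{for all $y\in\cU_0(x)$ outside a set of probability $\delta$.}
\end{equation}

\begin{lemma}\label{l.hull}
Let $\cU$ be $\cW^u$ or $\cW^+$. There is an invariant subbundle $H\supset F$, smooth along $\mu$-almost every leaf, with the following property. Given $A$ and $j$, there are $r$ and a measurable $C$ such that, for every $E\subset\cU_n(x)$ of probability at least $1/2$,
$$
\|\eta|_H\|_{C^j}\le C(x)C(f^nx)\Big(e^{(2\Lambda(\cE)+j\Lambda(TM))n}\sup_E\|\eta|_F\|+e^{-An}\|\eta\|_{C^r}\Big).
$$
The norm on the left is taken on the $f^n$-preimage of the unit neighborhood of $\cU_0(f^nx)$ in its leaf.
\end{lemma}

\begin{proof}
Let $H(y)$ be the common kernel at $y$ of the sections in $\cP^0$. It is independent of $A'$ once $A'$ is large. Its dimension is almost everywhere constant, so $H$ is smooth off a closed null subset of the leaf. That subset is equivariant and misses a neighborhood of a typical point, so it is empty by recurrence.

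The restriction of $f^n_*\eta^x$ to $H$ depends only on $f^n_*\bar\eta$, which is controlled by \eqref{e.anti} and Lemma~\ref{l.poly}(3). Passing from time $0$ to time $n$ and back costs the stated exponential factor. In the remainder this factor is absorbed by increasing $A$.
\end{proof}

We call $H$ the \emph{hull} of $F$ along $\cU$. Letting $n\to\infty$ shows that a smooth germ annihilating $F$ along the leaf also annihilates $H(x)$. So $H$ is the smallest bundle containing $F$ that is locally smooth along $\cU$. This description does not mention $\mu$, and shows that the hull of a continuous bundle is defined and measurable $m$-almost everywhere.

\subsection{A Tail Bound}

\begin{lemma}\label{l.tail}
There is $C_0$, depending only on $f$, with the following property. Let $H\subset\cE$ be invariant and smooth along $\mu$-almost every $\cW^u$-leaf, and let $r\ge1$. For small $\tau$, and for $y$ outside a set of measure $\tau$, every unit vector of $H$ over the disk $\cW^u(y,2)$ extends to a section of $H$ over that disk with $C^r$ norm at most $\tau^{-C_0\Lambda(\cE)}$.
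\end{lemma}

\begin{proof}
We may increase $r$. Let $\ell(y)$ be the largest $\ell\le1$ such that, on $\cW^u(y,\ell)$, the orthogonal projection onto $H$ has $j$-th derivative at most $\ell^{-j}$ for $1\le j\le r$. Put $T(\ell)=\mu\{y:\ell(y)<\ell\}$, which tends to $0$ with $\ell$.

Given a small $\ell$, take $n=O(\log(1/\ell))$ such that all derivatives of $f^{-n}$ along $\cW^u$ are $O(\ell^2)$. Suppose $\ell(f^{-n}y)\ge\ell$, and push forward a unit Pl\"ucker vector of $H$. We get a Pl\"ucker section $\sigma$ over $\cW^u(y,3)$ with $|\sigma|\ge\ell^b$ and $\|\sigma\|_{C^r}\le\ell^{-b}$. The exponent $b\ge1$ does not depend on $r$, so we may assume $r>12b$.

Put $\delta=\ell^{1/4}$, and rescale a disk of radius $\delta$ to unit size. There $\sigma$ is $O(\ell^{2b})$-close in $C^r$ to a polynomial $P$ of degree less than $r$. A scalar polynomial $p$ of bounded degree satisfies $|\partial_ip|\le\delta^{-1}|p|$ off a set of measure $O(\delta)$, as one sees by factoring it on lines. Apply this to all derivatives of the components of $P$. Off a set of relative measure $O(\delta)$ we get $|D^jP|\le C\delta^{-j}|P|$ for all $j$. At such a point $y'$ we have $\ell(y')\ge c\delta^2\ge\ell^{3/4}$.

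So the set where $\ell(f^{-n}y)\ge\ell$ and $\ell(y)<\ell^{3/4}$ meets each unit unstable disk in measure $O(\delta)$. The conditional densities are bounded, and $\mu$ is invariant. Hence
$$T(\ell^{3/4})\le T(\ell)+C\ell^{1/4}.$$
Iterating gives $T(\ell)=O(\ell^{1/3})$. Now take $\ell=\tau^4$. If $\ell(f^{-n}y)\ge\ell$, pull the given vector back by $f^{-n}$, extend it using the projection onto $H$, and push the extension forward. Its norm is $O(e^{2\Lambda(\cE)n})$.
\end{proof}

\section{From Typical Paths to All Paths}\label{s.paths}

\subsection{Statements}

Let $\cW^{(j)}$ be $\cW^u$ for even $j$ and $\cW^s$ for odd $j$. We list the corners of a path backwards, as $x=x_k,x_{k-1},\dots,x_0$, with $x_j\in\cW^{(j)}(x_{j+1})$. In the \emph{random path of level $n$}, the point $x_k$ has law $\mu$, and $x_j$ is chosen at random in the plaque $\cW^{(j)}_n(x_{j+1})$. Every corner then has law $\mu$, and whp the legs are exponentially short.

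\begin{prop}\label{p.all}
Let $F\subset\cE$ be a H\"older invariant subbundle, and let $K_i$ be sets with $\mu(K_i)\to1$. The following holds for almost every $x$. Suppose that a smooth section $\eta$ of $\cE^*$ satisfies $\|\eta|_{F(z)}\|=O(d(x,z)^N)$ on $K_i$, for all $i$ and $N$. Then for all $k$ and $N$ we have $\|\eta|_F\|=O(\rho^N)$ along every path from $x$ with $k$ legs of length at most $\rho$.
\end{prop}

Fix an order $r$. Say that a set $S\subset M$ has \emph{rank at most $R$ at precision $\tau$} if there is a subspace of $C^\infty(M)$, of codimension at most $R$, on which $\sup_S|g|\le\tau\|g\|_{C^r}$.

\begin{prop}\label{p.thick}
There are $k$ and $c>0$ such that the following holds for all large $N$ and every order $r$. Let $\Gamma_n$ be sets of random paths of level $n$ with probability tending to $1$. Then, whp in $x$, the set of endpoints of paths in $\Gamma_n$ that start at $x$ does not have rank at most $cN^d$ at precision $e^{-Nn}$.
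\end{prop}

\subsection{Iterated Hulls}

Let $\cD_N$ be the dual of the bundle of $N$-jets of sections of $\cE^*$. Fix large integers $L$ and $N$, and put $N_0=0$ and $N_j=L^jN$ for $j\ge1$. We define invariant subbundles $\cL_j\subset\cD_{N_j}$, starting with $\cL_0=F$. Let $H_j$ be the hull of $\cL_j$ along $\cW^{(j)}$. Then $\cL_{j+1}(y)$ is spanned by the functionals
$$\eta\mapsto\partial^\alpha\big(\xi(\eta)\big)(y),\qquad|\alpha|\le N_{j+1}-N_j,$$
where $\xi$ is a smooth section of $H_j$ along the leaf, and the derivatives are taken along the leaf. Write $|\eta|_{j,y}$ for the supremum of $|\xi(\eta)|$ over unit vectors $\xi\in\cL_j(y)$.

\begin{lemma}\label{l.lower}
There are $C_1$, depending only on $f$ and $\cE$, and $r$ with the following property. Let $\Gamma_n$ have probability at least $1-\eps$. For $x$ outside a set of measure $2^k\eps+o(1)$, and for all $\eta$,
$$|\eta|_{k,x}\le e^{C_1N_kn}\sup|\eta|_{0,x_0}+e^{-n}\|\eta\|_{C^r},$$
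where the supremum is over the paths in $\Gamma_n$ that start at $x$.
\end{lemma}

\begin{proof}
Call a full path good if it belongs to $\Gamma_n$. Call $(x_k,\dots,x_{j+1})$ good if at least half of its one-step continuations are good, and the constants of Lemma~\ref{l.hull} at $x_{j+1}$ and $f^{\pm n}x_{j+1}$ are at most $n$. At each step the probability of failure at most doubles, up to $o(1)$. For a good segment, Lemma~\ref{l.hull} applied to the jet of $\eta$ gives
$$|\eta|_{j+1,x_{j+1}}\le e^{CN_{j+1}n}\sup|\eta|_{j,x_j}+e^{-An}\|\eta\|_{C^r},$$
with the supremum over good continuations and $A$ as large as we like. Compose these inequalities.
\end{proof}

For the opposite estimate, fix $A$, let $\rho$ be small, and put $t=\lfloor\log(1/\rho)/(10\Lambda(TM))\rfloor$. Composition with $f^{\pm t}$ multiplies $C^r$ norms by $O(\rho^{-r/10})$. A typical point $y$ is \emph{tame} if Lemma~\ref{l.tail}, or its stable version, holds with $\tau=\rho^A$ and $r=N_k+1$ for every $H_j$, $j<k$, at the points $y$ and $f^{\pm t}y$. A path is tame if its corners are.

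Consider a leg of a tame path, or its image under $f^{\pm t}$, and suppose its length is $\ell\le2$. Extend a unit vector of $\cL_j(x_j)$ by Lemma~\ref{l.tail}, and apply Taylor's formula at $x_{j+1}$. We get
\begin{equation}\label{e.step}
|\eta|_{j,x_j}\le\rho^{-C_2A(N_j+1)}\Big(|\eta|_{j+1,x_{j+1}}+\ell^{N_{j+1}-N_j}\|\eta\|_{C^{N_{j+1}+1}}\Big),
\end{equation}
where $C_2$ depends only on $f$ and $\cE$.

\begin{lemma}\label{l.tame}
Given $k$ and $\beta>1$, there is $A$, independent of $L$ and $N$, such that the following holds for almost every $x$ and all small dyadic $\rho$. Every path from $x$ with $k$ legs of length at most $\ell\in[\rho,1]$ is $\rho^\beta$-close to a tame path from $x$ with legs of length at most $2\ell$.
\end{lemma}

\begin{proof}
Let $Z_0$ be the set of points that are not tame. Let $Z_{j+1}$ be the union of $Z_0$ with the set of $y$ for which $Z_j\cap\cW^{(j)}(y,2)$ has volume greater than $\mu(Z_j)^{1/2}$. By Fubini's theorem, $\mu(Z_j)=O(\rho^{A/2^j})$. By the Borel--Cantelli lemma, $x\notin Z_k$ for small dyadic $\rho$. We can then choose the new corners successively, the $j$-th outside $Z_j$. An error $\epsilon$ at one corner becomes $O(\epsilon^{\theta_0}+\rho^{A/(2^kd)})$ at the next. Take $A$ large.
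\end{proof}

\subsection{Proofs of the Propositions}

\begin{proof}[Proof of Proposition~\ref{p.all}]
Given $k$ and $\beta$, choose $A$ by Lemma~\ref{l.tame}, and then $L$ much larger than $C_2A$. Apply Lemma~\ref{l.lower} with $\Gamma_n=\{x_0\in K_i\}$, discarding the paths whose legs are not exponentially short. Almost every $x$ satisfies its conclusion for some $i$ and infinitely many $n$. So $|\eta|_{k,x}=0$.

On a tame path with legs at most $2\rho$, inequality \eqref{e.step} gives inductively $|\eta|_{j,x_j}=O(\rho^{N_{j+1}/2})$. Since $F$ is H\"older, $\|\eta|_F\|=O(\rho^{N_1/2}+\rho^{\theta_0\beta})$ at the end of every path with legs at most $\rho$. Both $N$ and $\beta$ are arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.thick}]
Take $\cE=F=M\times\R$, and fix a typical $x$. By accessibility there is $k$ such that the endpoints of paths from $x$ with $k$ legs of length at most $1$ form a set of positive volume. Put $\beta=kd+1$, choose $A$ by Lemma~\ref{l.tame}, and then choose $L$ large. Let $R=\dim\cL_k$. We claim that $R\ge cN^d$, with $c$ independent of $N$.

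Divide the tame paths from $x$ with legs at most $2$ into $O(\rho^{-kd})$ classes, so that in each class the set $S_j$ of $j$-th corners has diameter at most $\rho$. The appropriate map $f^{\pm t}$ shortens any leg to length at most $\rho^{c'}$, where $0<c'<1$ depends only on $f$. Put $M_j=\lfloor c'N_{j+1}/5\rfloor$, so that $M_j\ge2N_j$. For each class we construct subspaces $V_j\subset C^\infty(M)$ of codimension at most $R$ such that
\begin{equation}\label{e.Vj}
|g|_{j,y}\le\rho^{M_j}\|g\|_{C^{3M_j}}\qquad(g\in V_j,\ y\in S_j).
\end{equation}
Let $V_k$ be the annihilator of $\cL_k(x)$. Suppose $V_{j+1}$ is given and, say, $\cW^{(j)}=\cW^s$. If $g\circ f^t\in V_{j+1}$, then $|g|_{j+1}\le\rho^{M_{j+1}/2}\|g\|_{C^r}$ on $f^tS_{j+1}$, for some large $r$. By \eqref{e.step} at time $t$,
$$|g|_j\le\rho^{2M_j}\|g\|_{C^r}\quad\text{on }f^tS_j.$$
We must lower $r$ before returning to time $0$. Let $Tg$ be the Taylor polynomial of $g$ of degree $3M_j-1$ at a point of $f^tS_j$, multiplied by a fixed cutoff. The set $f^tS_j$ has diameter $O(\rho^{0.9})$, so on it $|g-Tg|_j=O(\rho^{1.8M_j})\|g\|_{C^{3M_j}}$. Also $\|Tg\|_{C^r}=O(\|g\|_{C^{3M_j}})$. Returning to time $0$ costs a factor $O(\rho^{-0.4M_j})$. Hence $V_j=\{g\circ f^t:(Tg)\circ f^t\in V_{j+1}\}$ satisfies \eqref{e.Vj}.

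Let $D$ be least with $\binom{D+d}{d}>R$. For each class there is a polynomial of degree at most $D$ and norm $1$, in a chart, that is $O(\rho^{M_0})$ on $S_0$. The corresponding sublevel set has volume $O(\rho^{M_0/D})$ by the Remez inequality. The $\rho^\beta$-neighborhood of its boundary has volume $O(\rho^\beta)$ by \cite{Wo}. By Lemma~\ref{l.tame}, the endpoints of all our paths therefore lie in a set of volume $O(\rho^{M_0/D-kd}+\rho)$. Letting $\rho\to0$ forces $D\ge M_0/(kd)$, which proves the claim.

Now let $x$ satisfy the conclusion of Lemma~\ref{l.lower}, and suppose the set of endpoints has rank less than $R$ at precision $e^{-(C_1N_k+1)n}$. Then $|g|_{k,x}\le2e^{-n}\|g\|_{C^r}$ on a subspace of codimension less than $R$. This is impossible for large $n$, since $|\cdot|_{k,x}$ is a norm on some $R$-dimensional space. Finally, $C_1N_k$ is a fixed multiple of $N$.
\end{proof}

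\section{Taylor Expansion of the Hull}\label{s.taylor}

From now on $\cE=\bigwedge^{\dim E^s}TM$, and $F\subset\cE$ is the line defined by $E^s$. Let $H^u$ and $H^+$ be its hulls along $\cW^u$ and $\cW^+$. In this section we work with $m$, and $K$ ranges over an increasing sequence of Lusin sets that exhausts $m$.

\begin{prop}\label{p.taylor}
For almost every $x$ there is a smooth subbundle $\tilde H_x$ near $x$ such that $\dist(H^+(z),\tilde H_x(z))=O(d(x,z)^N)$ on $K$, for every $K$ and $N$.
\end{prop}

By Lebesgue density, the jets of $\tilde H_x$ at $x$ are unique, and hence equivariant. Their restrictions to $\cW^u(x)$ are the jets of $H^+$ along that leaf.

\begin{proof}
Restrict to an invariant set on which $\dim E^+$ and $\dim H^+$ are constant and the positive exponents exceed $3\lambda$, with $0<\lambda<1$. Fix $K$, a typical $x\in K$, and $N$. Put
$$D_n=\{z:d(f^{-j}z,f^{-j}x)\le e^{-\lambda n}\text{ for }0\le j\le n\}.$$
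In the exponential chart at $f^{-n}x$, project to $E^{\le0}$ along $E^+$. Let $\zeta$ be $e^{\lambda n}$ times this projection, composed with $f^{-n}$.

\medskip\noindent\textbf{Step 1. Interpolation nodes.}
Let $D_n'$ be defined like $D_n$, with half the radius. A maximal separated set shows that the points of $K$ with $m(K\cap D_n)\le n^{-2}m(D'_n)$ have measure at most $n^{-2}$. So the opposite inequality holds at $x$ for large $n$.

Let $\chi$ be the sum of the positive exponents at $x$. In Lyapunov charts, the level sets of $\zeta$ are nearly horizontal graphs, expanded from time $-n$ to time $0$ with Jacobian $e^{\chi n+o(n)}$. Hence $m(D'_n)\ge e^{-(\lambda d+\chi)n-o(n)}$, while $\zeta_*(m|D_n)$ has density at most $e^{-(\lambda d+\chi)n+o(n)}$. So $\zeta(K\cap D_n)$ has volume at least $e^{-o(n)}$, and it lies in a ball of radius $e^{o(n)}$. By the Remez inequality, for any fixed degree there are $z_i\in K\cap D_n$ such that the $\zeta(z_i)$ are interpolation nodes whose Lagrange polynomials $p_i$ have coefficients $e^{o(n)}$.

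\medskip\noindent\textbf{Step 2. A grid.}
The line $F$ is a uniformly repelling section of $\mathbb P\cE$. A center-stable disk through $F(y)$ in $\mathbb P\cE$ is therefore the graph of a smooth line field $F_y$ over $\cC(y)$. Points of $\cC(y)$ that are exponentially close to $y$ follow its orbit for $Tn$ steps, with $T$ arbitrary. Backward contraction then gives $\dist(F,F_y)\le e^{-2Nn}$ at these points. We normalize both lines by a fixed linear form and treat them as vectors.

Put $\kappa=\theta_0\lambda/10$. Choose $t\in[\eps n,2\eps n]$ with $f^tx\in K$, where $\eps$ is so small that the exponential factor of Lemma~\ref{l.hull}, for $j=1$ and time $t$, is below $e^{\kappa n/2}$. The set $E=K\cap\cW^+_t(x)$ has probability greater than $1/2$. For $z\in K\cap D_n$ and $y\in E$, the disks $\cW^+_{\rm loc}(f^{-j}z)$ and $\cC(f^{-j}y)$, $0\le j\le n$, meet transversally in single points, and these points form an orbit segment. Call the point at time $0$ $[z,y]$. Subexponential growth along $\cC$, and backward contraction along $\cW^+$, give
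\begin{equation}\label{e.grid}
d([z,y],y)\le e^{-\lambda n/2},\qquad|\zeta([z,y])-\zeta(z)|\le e^{-\lambda n}.
\end{equation}

Consider sections $\eta=\sum\zeta^\alpha\eta_\alpha$ of $\cE^*$, of bounded degree in $\zeta$, whose coefficients have norm $e^{o(n)}$ in each $C^r$ near $x$. Put
$$e(\eta)=e^{-Nn}+\sup_{z,y}|\eta(F)([z,y])|.$$
Trivialize $\cE$ near $x$ and fix a complement $H'$ to $H^+(x)$. Let $\pi_z\eta$ be the section over $\cW^+_{\rm loc}(z)$ that agrees with $\eta$ on $H^+$ and vanishes on $H'$. Extend it to be constant along a fixed smooth transverse foliation. It has norm $e^{o(n)}$ in each $C^r$.

Let $a$ be the $C^1$ norm of $\pi_z\eta$ on the $e^{-\lambda n/2}$-neighborhood of $\cW_t^+(x)$. By \eqref{e.grid}, on $E$ we have $|\pi_z\eta(F)|\le e(\eta)+Cae^{-5\kappa n}$. Apply Lemma~\ref{l.hull} on the leaf of $x$, with $A$ large, and absorb the term containing $a$. We get
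\begin{equation}\label{e.a}
a\le e^{\kappa n}e(\eta).
\end{equation}

\medskip\noindent\textbf{Step 3. Improving the error.}
Parametrize $\cC(y)$ by $\zeta$. The $i$-th derivative of this parametrization is at most $e^{-i\lambda n+o(n)}$. So at the points $[z,y]$, the function $\eta(F)$ is within $e^{-Nn}$ of a polynomial $q_y(\zeta)$ of bounded degree. Take the nodes of Step~1 for this degree, and set
$$\eta'=\eta-\sum_ip_i(\zeta)\,\pi_{z_i}\eta .$$
By \eqref{e.grid}, the coefficients of $q_y$ are at most $e^{o(n)}e(\eta)$. By \eqref{e.grid} and \eqref{e.a}, the three numbers
$$q_y(\zeta(z_i)),\qquad \eta(F)([z_i,y])=\pi_{z_i}\eta(F)([z_i,y]),\qquad\pi_{z_i}\eta(F)([z,y])$$
differ by $O(e^{-4\kappa n}e(\eta)+e^{-Nn})$. Since $q_y=\sum q_y(\zeta(z_i))p_i$, we conclude that
$$e(\eta')\le e^{-\kappa n}e(\eta)+e^{-(N-1)n}.$$
The section $\eta'$ is of the same type as $\eta$, and agrees with it on $H'$. After a bounded number of such steps, \eqref{e.a} shows that the restriction of $\eta$ to $H^+(z)$ is at most $e^{-(N-2)n}$, for every $z\in K\cap D_n$.

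\medskip\noindent\textbf{Step 4. Conclusion.}
Write $H^+(z)$ as the graph of a matrix $R(z):H^+(x)\to H'$. Starting Step~3 from a basis of $H'^*$, we approximate $R$ on $K\cap D_n$, within $O(e^{-(N-2)n})$, by a smooth function with $C^r$ norms $O(e^{Crn})$. The constant $C$ is independent of $N$ and $r$. On the ball of radius $e^{-2Cn}$, which lies in $D_n$, we may replace this function by a Taylor polynomial.

So for every $N$ and all small $\rho$ there is a polynomial $P_\rho$, of degree bounded in terms of $N$, with $|R-P_\rho|\le\rho^N$ on $K\cap B(x,\rho)$. As $x$ is a density point of $K$, the coefficients of degree $i$ of $P_\rho-P_{\rho/2}$ are $O(\rho^{N-i})$. Thus $R|K$ has a Taylor expansion of order $N-1$ at $x$. Borel's lemma gives $\tilde H_x$.
\end{proof}

\section{The Weak Unstable Directions}\label{s.weak}

\begin{prop}\label{p.equal}
$H^u=H^+$ almost everywhere.
\end{prop}

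Fix a component $\mu$. By minimality of hulls, it suffices to show that $H^u$ is smooth along $\cW^+$ near almost every point.

\subsection{Extra Invariance}

Let $\nu$ be an ergodic measure of a $C^\infty$ diffeomorphism $f$ of a closed manifold. Each unstable manifold carries the unipotent group of \emph{strictly subresonant maps}. In normal coordinates, these add to each coordinate a polynomial of strictly lower weight, so they include the translations. A measurable family of connected algebraic subgroups $U(x)$ is \emph{compatible} with $\nu$ if it is equivariant and constant along almost every orbit $\cU(x)=U(x)x$, these orbits cut the unstable plaques into a measurable partition, and the conditional measures on them are Haar. Put
$$\Delta(x',y)=\dist\big(\cU_{\rm loc}(x'),\cC(y)\big).$$
The family is \emph{quantitatively nonintegrable} if there is $\alpha>0$ with the following property. For each $\delta>0$ there is a compact set $K$ with $\nu(K)>1-\delta$ such that, when $n$ is large and $x,f^{\pm n}x\in K$, a proportion at least $1-\delta$ of the $x'\in\cW^-_n(x)$ satisfy $\Delta(x',y)\ge e^{-\alpha n}$ for a proportion at least $1-\delta$ of the $y\in\cU_n(x)$.

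\begin{otherthm}[{\cite[\S3]{BEFR}}; see also {\cite[\S5]{Fi}}]\label{t.BEFR}
A nontrivial compatible family that is quantitatively nonintegrable is strictly contained in another compatible family, possibly defined on a finite measurable extension.
\end{otherthm}

The theorem is stated in \cite{BEFR} for flows, and applies to diffeomorphisms by suspension.

\subsection{Lifts}

A \emph{lift} consists of the following data.
\begin{itemize}
\item A tower $Q\to M$ of Grassmann bundles of linear extensions, starting with that of $\cE$. We still write $f$ for the dynamics.
\item An ergodic measure $\nu$ on $Q$ that projects with finite fibers to the copy of $\mu$ on the graph of $H^u$.
\item An invariant measurable sublamination $\cU$ of the unstable lamination of $\nu$. Its leaves are smooth, carry absolutely continuous conditional measures, and contain lifts of the $\cW^u$-leaves.
\end{itemize}
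The graph of $H^u$ over $\cW^u$ is a lift. Because the fibers are finite, the projection of a leaf to $\cW^+$ is an immersion at almost every point. Choose a lift with $\dim\cU$ maximal. If $\dim\cU=\dim E^+$, where $E^+\subset TM$, then $H^u$ is locally smooth along $\cW^+$. So we assume $\dim\cU<\dim E^+$ and seek a contradiction.

The stable and unstable leafwise measures of $\nu$ project isomorphically to those of $\mu$. This follows from Ledrappier's invariance principle \cite{Le}, used as in \cite[\S4]{EM}. Indeed, at each stage of the tower a typical subspace is the sum of its intersections with the Oseledets spaces. Each Oseledets space has a single exponent, so it carries a stable holonomy, and this holonomy preserves the fiber measures. Subspaces related by holonomy are exponentially asymptotic. Distinct atoms of one fiber are not, by recurrence.

\begin{lemma}\label{l.noqni}
The leaves of a maximal lift are coordinate subspaces in suitable normal coordinates. They are the orbits of a compatible family, which is not quantitatively nonintegrable.
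\end{lemma}

\begin{proof}
Consider the jets of functions on the unstable manifold that vanish on $\cU(x)$. They form an invariant subbundle, which splits along Oseledets spaces. In normal coordinates the Oseledets spaces consist of weighted homogeneous polynomials. So the leaf is defined, to high order at $x$, by such polynomials with independent differentials. On $\cU_n(x)$ they decay faster than any nonzero element of the corresponding space $\cV(x)$, so they vanish on the leaf. Take them as coordinates.

The leaf is now a coordinate subspace, on which $f$ has constant Jacobian. The conditional density is almost constant on most of $\cU_n(x)$ for large $n$, so it is constant by invariance. Let $U(x)$ be the identity component of the stabilizer of the leaf among strictly subresonant maps. It contains the translations of the leaf and preserves its Lebesgue measure, so it is compatible.

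A strictly larger connected group has larger orbits. If Theorem~\ref{t.BEFR} applied, we would add to the tower the jets of those orbits, of an order high enough to determine them. This absorbs the finite extension and gives a lift of larger dimension.
\end{proof}

\begin{lemma}\label{l.gap}
In a maximal lift, let $x$ have law $\nu$, and choose $x'\in\cW^-_n(x)$ and $y\in\cU_n(x)$ independently. For every $N$, whp $\Delta(x',y)\le e^{-Nn}$.
\end{lemma}

\begin{proof}
Take coordinates $(a,b,c)$ on $Q$ at $x$, along $T_x\cU$, a complement of it in the unstable space, and the center-stable space. Let $x'$ and $y$ lie in a Lusin set. Then $\cU_{\rm loc}(x')$ is a graph $(b,c)=(\alpha_1(a),\alpha_2(a))$, and $\cC(y)$ is a graph $(a,b)=(\beta_1(c),\beta_2(c))$. The gap $\Delta$ is comparable to $|\alpha_1(a)-\beta_2(\alpha_2(a))|$ at the fixed point $a$ of $\beta_1\circ\alpha_2$.

All these points are exponentially close to $x$, and $D\beta_1$ is exponentially small there by H\"older continuity on Pesin blocks. So finitely many iterations compute this vector up to $O(e^{-Nn})$. The result is a polynomial in the coordinates of $x'$ and $y$ and in the Taylor coefficients of the two graphs at these points.

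A jet of a submanifold is a line in a linear extension, through the Pl\"ucker embedding, and its Taylor coefficients are ratios of linear forms. Clearing denominators and taking tensor powers gives invariant line bundles $F^\mp$ and a vector-valued finite sum $\Theta=\sum\eta_i^-\otimes\eta_i^+$ of products of smooth sections, such that
$$\Delta(x',y)\asymp\|\Theta|_{F^-(x')\otimes F^+(y)}\|\quad\text{up to }O(e^{-Nn}).$$

Apply Lemma~\ref{l.poly} in each variable, with $A$ large, to get a tensor $\bar\Theta\in\cV^-(x)\otimes\cV^+(x)$. By Oseledets' theorem, $(f_*^{-n}\otimes f_*^n)\bar\Theta$ has an exponential rate, possibly $-\infty$. The lines $F^\mp$ have exponential rates too. So there is $\omega\le\infty$ with the following properties when $f^{\pm n}x$ lie in a Lusin set. First, $\Delta\le e^{-\min(\omega,N)n+o(n)}$ at all the points considered. Second, if $\omega<N$, then two applications of \eqref{e.anti} give $\Delta\ge e^{-\omega n-o(n)}$, outside arbitrarily small proportions of the $x'$ and then of the $y$.

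If $\omega<N$ for some $N$, then $\omega$ is the typical decay rate of the gap, and we call it $\omega(x)$. Otherwise put $\omega(x)=\infty$. Shifting either plaque level by a bounded amount does not change this rate. So $\omega(x)$ is independent of the partitions and is $f$-invariant, hence constant. If it were finite, Egorov's theorem would give quantitative nonintegrability with $\alpha=\omega+1$. So it is infinite.
\end{proof}

\subsection{Paths with Many Legs}

We now use plaques pulled back from $M$, and measure distances in $M$. Fix $\eps>0$, depending only on $\mu$, so that whp the plaques of level $n$ have diameter less than $e^{-5\eps n}$. Given $T\ge1$, say that $y'$ \emph{shadows} $y$ if $d(f^jy,f^jy')\le e^{-\eps n}$ for $0\le j\le t=\lfloor Tn\rfloor$.

\begin{lemma}\label{l.shadow}
Let $x$ and $x'$ be as in Lemma~\ref{l.gap}. Let $\cG\subset\cU_n(x')$ be a random set whose conditional measure tends to $1$ in probability. Then the same is true of the set of $y\in\cU_n(x)$ that are shadowed by a point of $\cG$.
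\end{lemma}

\begin{proof}
Add to the tower the $r$-jets of the projected leaves, with $r$ large. The lift is still maximal. By Lemma~\ref{l.gap}, whp there is $p\in\cU(x')$ such that, for $j\le t$, we have $d(f^jp,f^jy)\le e^{-3\eps n}$ and the $r$-jets of the leaves at these two points are exponentially close. Let $P_j$ be the polynomial graph representing the jet at $f^jp$, and put $\rho=e^{-2\eps n}$.

Start from the ball of radius $\rho/4$ about $f^tp$ in $P_t$. Repeatedly apply $f^{-1}$ and project to the next graph $P_j$; at the end, project to $\cU(x')$. The tangent planes are exponentially close to $T\cU(f^jy)\subset E^+$. So the points stay within $e^{o(n)}\rho$ of $f^jp$, and each projection moves them by $O(\rho^{r/2})$. For the same reason, the total Jacobian is $1+o(1)$ times that of $f^{-t}|\cU$ at $f^ty$. We obtain a disk $D(y)\subset\cU(x')$ whose volume is comparable to that of $f^{-t}\cU(f^ty,\rho)$. If $r$ is large in terms of $T$, the true orbits of its points stay within $o(\rho)$ of these pseudo-orbits. In particular they shadow $y$.

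Among the points $y$ as above that are not shadowed by $\cG$, choose a maximal set whose images under $f^t$ are $\rho$-separated in the leaf. Their disks $D(y)$ are disjoint and miss $\cG$. The total volume of these disks is at least a constant times the volume of the unshadowed set. By Lusin's theorem, the plaques $\cU_0(f^nx)$ and $\cU_0(f^nx')$ are whp close, together with their densities. So the part of the disks outside $\cU_n(x')$ has relative measure tending to $0$. The part inside lies in the complement of $\cG$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.equal}]
Lift a random path $x=x_k,\dots,x_0$ to $Q$, with $k$ as in Proposition~\ref{p.thick}. An unstable leg does not change the plaque $\cU_n$. At a stable leg, insert an independent random point of the common $\cW^-_n$-plaque, and apply Lemma~\ref{l.shadow} twice. Working back from $x_0$, we find that whp a random $y\in\cU_n(x)$ is followed, within $2ke^{-\eps n}$ and for time $Tn$, by some $y'\in\cU_n(x_0)$.

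Fix $N$ and take $T$ large. Then $y'$ lies within $e^{-(N+2)n}$ of the center-stable disk $\cC(y)\subset M$. Let $\cV$ be the space of Lemma~\ref{l.poly} for scalar functions on $\cU$, with $A=N+2$. It consists of polynomials of degree $O(N)$ on a coordinate subspace, so its dimension $q$ is $O(N^{\dim\cU})$. Choose independent points $y_1,\dots,y_q\in\cU_n(x)$, with partners $y_i'$. By Lemma~\ref{l.poly}(2), evaluation at the $f^ny_i$ is almost surely an isomorphism $\cV(f^nx)\to\R^q$. The plaques of $f^nx$ and $f^nx_0$, and their spaces $\cV$, are whp close by Lusin's theorem. So whp evaluation at the $f^ny'_i$ is an isomorphism on $\cV(f^nx_0)$, with inverse of norm at most $n$.

Require that $g|_{\cC(y_i)}$ vanish at $y_i$ to order $\lceil(N+3)/\eps\rceil$, for each $i$. The number of these conditions is
$$O(N^{\dim\cU+\dim E^{\le0}})=O(N^{d-1}).$$
They imply $|g(y'_i)|=O(e^{-(N+2)n})\|g\|_{C^r}$. By Lemma~\ref{l.poly}(3), it follows that $|g(x_0)|\le e^{-Nn}\|g\|_{C^r}$. By Fubini's theorem, the $y_i$ can be fixed as functions of $x$. For large $N$ this contradicts Proposition~\ref{p.thick}.
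\end{proof}

\section{Proof of Theorem~\ref{t.local}}\label{s.model}

Fix a typical point $x$. We describe the objects attached to stable legs. Their unstable counterparts come from $f^{-1}$ and carry a prime.

\subsection{Homogeneous Frames}

Call a smooth tensor field $T$ near $x$ \emph{homogeneous of exponent $\kappa$} if each of its jets at $x$ lies in the Oseledets space of exponent $\kappa$. Equivalently, each jet of $f^t_*T$ at $f^tx$ has norm at most $e^{\kappa t+o(|t|)}$ as $t\to\pm\infty$. Exponents add under products, contractions and Lie derivatives. A homogeneous function that is nonzero at $x$ has exponent $0$.

An equivariant surjection maps Oseledets spaces onto Oseledets spaces. With Borel's lemma, this lets us choose:
\begin{itemize}
\item coordinates $z=(z^s,z^c,z^u)$ centered at $x$, with $z_j$ homogeneous of exponent $-\lambda_j$, where the $\lambda_j$ are the exponents of $E^s$, $E^c$ and $E^u$;
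\item a homogeneous frame $\Sigma_0,\Sigma_1,\dots$ of $\cE$, with exponents $\kappa_i$, such that $\Sigma_0(x)$ spans $F(x)$ and $\Sigma_0,\dots,\Sigma_p$ span $\tilde H_x$ to infinite order at $x$.
\end{itemize}
By domination, $\kappa_i>\kappa_0$ for $i>0$. Let $dz^s$ be the wedge of the differentials of the stable coordinates. We can arrange that $dz^s(\Sigma_0)=1$ and $dz^s(\Sigma_i)=0$ for $i>0$.

For each stable index $l$, define vector fields $Y_{il}$ as follows: $Y_{il}g$ is the value on $\Sigma_i$ of the form $dz^s$ with $dz_l$ replaced by $dg$. For stable $j$, we have $Y_{0l}z_j=\delta_{lj}$, and $Y_{il}z_j=0$ when $i>0$. Let $F$ be spanned by $\sum a_i\Sigma_i$, with $a_0=1$. The fields $\sum_ia_iY_{il}$ then span $E^s$, and they translate the coordinates $z^s$ along stable leaves. By Propositions~\ref{p.taylor} and~\ref{p.all},
\begin{equation}\label{e.small}
a_i=O(\rho^N)\text{ for $i>p$, along all paths from $x$ with $k$ legs of length at most $\rho$,}
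\end{equation}
for every $k$ and $N$. From now on the fields $Y_{il}$ with $i\le p$, and their primed counterparts, are called \emph{letters}. We write $Y_I$ for a product of letters.

\begin{lemma}\label{l.bracket}
The letters and their iterated brackets span $T_xM$.
\end{lemma}

\begin{proof}
Suppose they span only $d'<d$ dimensions. In the Lie algebra they generate, choose a complement $X_1,\dots,X_{d'}$ to the fields that vanish at $x$. By the Poincar\'e--Birkhoff--Witt theorem, the functionals $g\mapsto Y_Ig(x)$, $|I|\le N$, lie in the span of the $X^\alpha g(x)$, $|\alpha|\le N$. So their common kernel has codimension $O(N^{d-1})$.

By \eqref{e.small}, a path with $k$ legs of length $\rho$ is a trajectory of the letters with bounded controls, up to an error $O(\rho^N)$ in the velocity. Iterated integration shows that functions in the kernel are $O(\rho^N)\|g\|_{C^{N+1}}$ at its endpoint. By Proposition~\ref{p.thick}, this cannot happen on a set of $x$ of positive measure.
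\end{proof}

\subsection{The Nilpotent Model}

The letter $Y_{il}$ has exponent $\lambda_l+(\kappa_i-\kappa_0)$. Give it the \emph{weight} $w_{il}=|\lambda_l|+(\kappa_i-\kappa_0)$, and weight the primed letters symmetrically. Let $v(g)$ be the least total weight of a word $I$ with $Y_Ig(x)\ne0$.

Choose brackets $X_1,\dots,X_d$, of weights $w_1,\dots,w_d$, whose values at $x$ form a basis adapted to the filtration by weight. Let $y$ be the associated coordinates of the second kind, so that $\partial_y^\alpha g(0)=X^\alpha g(x)$. The Poincar\'e--Birkhoff--Witt argument, keeping track of weights, shows that $v(g)$ is the weighted order of vanishing of $g$ in $y$. These are the privileged coordinates of sub-Riemannian geometry \cite{Be}, and they are the coordinates of Theorem~\ref{t.local}.

From here on $y$ denotes the coordinates rescaled at level $n$. The symbols $\theta$ and $C$ denote small and large constants, which may change from line to line. A letter lowers $v$ by at most its weight. So on the unit cube
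$$e^{-w_{il}n}Y_{il}=\hat Y_{il}+O(e^{-\theta n}),$$
where $\hat Y_{il}$ is a polynomial field of weighted degree $-w_{il}$. The fields $\hat Y$ and $\hat Y'$ are divergence free, and they generate a graded nilpotent Lie algebra $\fg$. Its simply connected group $G$ acts on $\R^d$ on the right. The fields $\hat X_j$ form a basis at every point.

Suppose $Y_Iz_j(x)\ne0$. Then the exponents of the letters of $I$ sum to $\lambda_j$, so the weight of $I$ is at least $|\lambda_j|$. Equality holds only if all the letters are of the form $Y_{0l}$, in which case $z_j$ is stable, or all are of the form $Y'_{0l}$, in which case it is unstable. Consequently,
\begin{equation}\label{e.center}
e^{|\lambda_j|n}z_j=O(e^{-\theta n})\quad\text{on the unit cube, for center coordinates $z_j$.}
\end{equation}
For the stable and unstable coordinates, the functions $e^{|\lambda_j|n}z_j$ equal polynomials $\pi(y)=(s,u)$ up to $O(e^{-\theta n})$. The fields $\hat Y_{0l}$ and $\hat Y'_{0l}$ act on $\pi$ as unit translations, and the other $\hat Y$, $\hat Y'$ preserve it. This defines a homomorphism, also called $\pi$, from $G$ to the $(s,u)$-space. Let $G_0$ be its kernel, with Lie algebra $\fg_0$.

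\subsection{The Controls}

Fix a small $\delta>0$ and put $\ell=e^{-\delta n}$. \emph{The constants $\theta$ and $C$ will not depend on $\delta$.} Until further notice, $n$ ranges over the times at which $f^{\pm n}x$ lie in a fixed Lusin set of $\mu$-measure greater than $1/2$. These times have gaps $o(n)$. Let
$$\cR=\{|z_j|\le e^{-(|\lambda_j|+\delta/2)n}\text{ for all }j\}.$$
This set contains the region $|y|\le C\ell$.

\begin{lemma}\label{l.orbit}
Fix $N$ and finitely many homogeneous tensors $T$, including the $z_j$. Let $r$ be large, and let $T^t$ be the Taylor polynomial of order $r$ of $f^t_*T$ at $f^tx$. For large $n$, all $q\in\cR$ and all $|t|\le n$,
$$d(f^tq,f^tx)\le e^{-\delta n/3},\qquad|f^t_*T-T^t|(f^tq)\le e^{-Nn}.$$
\end{lemma}

\begin{proof}
Use induction on $|t|$. As long as the first bound holds, $f_*T^t-T^{t+1}$ is at most $e^{Cn-r\delta n/3}$ along the orbit, with $C$ independent of $r$ by homogeneity. Summing these errors gives the second bound at the next time. The functions $e^{\lambda_jt}z_j^t$ form a chart at $f^tx$ with distortion $e^{o(n)}$, and their values at $f^tq$ are $e^{\lambda_jt}z_j(q)$ up to a negligible error. This gives the first bound at the next time.
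\end{proof}

Jets on $\cW^u(x)$ that vanish at $x$ have exponents at most $-\lambda$, where $\lambda$ is the least exponent of $E^u$. So $z^s$ and $z^c$ vanish to infinite order along $\cW^u(x)$. For $|u|\le C\ell$, let $q_u\in\cR$ be the point of $\cW^u_{\rm loc}(x)$ whose unstable coordinates satisfy $e^{\lambda_jn}z_j=u_j$. Define the \emph{controls}
$$b_i(u)=e^{(\kappa_i-\kappa_0)n}a_i(q_u),\qquad0\le i\le p.$$

\begin{lemma}\label{l.controls}
The controls are continuous and bounded by $1$, and have the following properties.
\begin{enumerate}
\item $|b_i(u)-b_i(u')|\le e^{o(n)}|u-u'|^{\theta_0}+e^{-n}$.
\item $e^{(\kappa_i-\kappa_0)n}a_i(y)=b_i(u(y))+O(e^{-\theta n})$ for $|y|\le C\ell$.
\item Polynomials $P_i$ of bounded degree satisfy $\max\|P_i\|\le\ell^{-C}\sup_{|u|\le\ell}\big|\sum P_ib_i\big|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $e^{(\kappa_i-\kappa_0)n}a_i(q)$ are the affine coordinates of $F(f^nq)$ in the frame $e^{-\kappa_in}f^n_*\Sigma_i$. By Lemma~\ref{l.orbit} we may replace this frame by its Taylor polynomial, whose norms and inverse are $e^{o(n)}$. The line $F$ is H\"older, and at $f^nx$ it is spanned by the zeroth vector. This gives the bound and (1). By \eqref{e.center}, the images under $f^n$ of $y$ and $q_{u(y)}$ are $O(e^{-\theta n})$ apart. This gives (2).

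For (3), let $\eta$ be the section near $f^nx$ whose components in the dual frame are $P_0(u),\dots,P_p(u),0,\dots,0$. Apply Lemma~\ref{l.hull} along $\cW^u$ at $f^nx$. Use a time $t\in[C\delta n,2C\delta n]$ at which the orbit is in the Lusin set and the plaque lies in $\{|u|\le\ell\}$. By Proposition~\ref{p.equal}, the first $p+1$ frame vectors span $H^u$ to high order. So the jet of $\eta|_{H^u}$ at $f^nx$ bounds the $P_i$, up to a factor $e^{o(n)}$. The remainder term is at most $e^{-At+o(n)}\max\|P_i\|$, and is absorbed.
\end{proof}

A \emph{model path} is a polygonal path in $(s,u)$-space, each leg of which changes only $s$ or only $u$. To a leg that changes $s$ by $t$ at height $u$ we assign the element
$$\exp\Big(\sum_{i,l}t_l\,b_i(u)\,\hat Y_{il}\Big)\in G,$$
and symmetrically for legs that change $u$. The \emph{product} of the path is the ordered product of these elements. Reversing a path inverts its product. The same increments define a true map $h$, which slides points along $\cW^s$ and $\cW^u$, changing the coordinates $e^{|\lambda_l|n}z_l$ by $t_l$.

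\begin{lemma}\label{l.compare}
Fix a bound on the numbers of legs, and let the increments be $O(\ell)$. Suppose $|y|\le\ell$, and that $y$ is reached from $x$ by a bounded number of exponentially short legs. Let $\gamma$ be the product of the model path from $\pi(y)$ with the given increments. Then $h(y)=y\gamma+O(e^{-\theta n})$, and the Jacobian of $h$ at $y$ is $1+O(e^{-\theta n})$.
\end{lemma}

\begin{proof}
By \eqref{e.small} and Lemma~\ref{l.controls}(2), a true stable leg solves
$$\dot y=\sum t_l\,b_i(u(y))\,\hat Y_{il}(y)+O(e^{-\theta n})$$
while it stays in $|y|\le C\ell$. Its speed is $O(\ell)$, so it does stay there. Along it $u$ changes by $O(e^{-\theta n})$. Thus we may freeze the controls, by Lemma~\ref{l.controls}(1), and apply Gronwall's inequality.

The Jacobian of the leg is the ratio, at its two ends, of the conditional density of $m$ with respect to $dz^s$. Computed at time $-n$, this ratio is a H\"older function of the pair of points, with constant $e^{o(n)}$. By \eqref{e.center}, it is within $O(e^{-\theta n})$ of the ratio for a pair on $\cW^s(x)$. The conditional volume forms are uniformly smooth, and equivariant up to scalars. So the one on $\cW^s(x)$ is homogeneous, and its density has exponent $0$. That density is therefore constant to infinite order at $x$.
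\end{proof}

\subsection{Accessibility in the Model}

\begin{lemma}\label{l.degree}
There is a continuous family of model paths from $0$, parametrized by a cube $I$ of dimension $\dim G$, with the following properties. The corners lie in $\{|s|,|u|\le\ell\}$, and the number of legs is bounded independently of $n$ and $\delta$. The product map $I\to G$ sends $\partial I$ outside the $\ell^C$-ball about the identity, and has degree $\pm1$ over that ball.
\end{lemma}

\begin{proof}
Let $A_j\subset G$ be the set of products of paths from $0$ with at most $j$ legs and with corners in the stated cube.

\medskip\noindent\textbf{Step 1.}
Let $P$ be a polynomial on $G$ of bounded degree, with $|P|\le\tau$ on $A_j$. Its restriction to a leg is polynomial. By Markov's inequality, $|\sum_ib_i(u)\hat Y_{il}P|\le C\tau/\ell$ on $A_{j-1}$, where the $\hat Y_{il}$ act as left-invariant fields. Along the $u$-legs issuing from a point of $A_{j-2}$, each $\hat Y_{il}P$ is a polynomial in $u$. So Lemma~\ref{l.controls}(3) gives $|\hat Y_{il}P|\le\ell^{-C}\tau$ on $A_{j-2}$. The same holds for primed fields. These fields generate $\fg$, and long words in them kill $P$. Iterating, we find that for some bounded $j$,
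\begin{equation}\label{e.zariski}
\|P\|\le\ell^{-C}\sup_{A_j}|P|.
\end{equation}

\medskip\noindent\textbf{Step 2.}
Let $S=\log(A_{j+2}\cap G_0)$, the set of logarithms of loops. Let $\xi$ be a unit linear form on $\fg_0$ that vanishes on $[\fg_0,\fg_0]$, and put $\tau=\sup_S|\xi|$. We claim that $\tau\ge\ell^C$.

Fix a polynomial section $\beta$ of $\pi$ with $\beta(0)=1$, and put $P(\gamma)=\xi(\log(\gamma\,\beta(\pi\gamma)^{-1}))$. Let $\gamma_{s,u}$ be the product of the path that goes first to $(s,0)$ and then to $(s,u)$. If $\gamma\in A_j$ lies over $(s,u)$, then $\gamma\gamma_{s,u}^{-1}$ is the product of a loop, so $|P(\gamma)-P(\gamma_{s,u})|\le\tau$. The function $P(\gamma_{s,u})$ is polynomial in $u$. Taking the two legs in the other order shows that it is within $\tau$ of a polynomial in $s$. By Lagrange interpolation on a grid in the cube, it is within $C\tau$ of a polynomial $R(s,u)$ of bounded degree. Apply \eqref{e.zariski} to $P-R\circ\pi$. Its restriction to $G_0$ is $\xi\circ\log$ minus a constant, and the claim follows.

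\medskip\noindent\textbf{Step 3.}
Let $S'$ consist of $S$ and the iterated brackets of its elements, and put $q=\dim\fg_0$. By Step~2, $S$ contains a basis modulo $[\fg_0,\fg_0]$ with determinant at least $\ell^C$. Going down the lower central series, $S'$ contains a basis of $\fg_0$ with determinant at least $\ell^C$. Choose a basis $v_1,\dots,v_q\in S'$ of maximal determinant. In this basis, every element of $S'$ has coordinates at most $1$ in absolute value.

We now straighten curves, as in Goto's proof of Yamabe's theorem \cite{Go}. Shrinking the loops gives curves $c_i:[0,1]\to S'$ from $0$ to $v_i$. For $t\in[-4q,4q]^q$ put
$$\Psi(t)=\sum_i\big(\lfloor t_i\rfloor v_i+c_i(t_i-\lfloor t_i\rfloor)\big).$$
This map is continuous, and the coordinates of $\Psi(t)-\sum t_iv_i$ are at most $2q$. So $\Psi$ has degree $\pm1$ over the unit parallelepiped of the basis, which contains a ball of radius $\ell^C$.

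The vector $\Psi(t)$ is a fixed Lie polynomial, with integer coefficients, in the logarithms of boundedly many loops that depend continuously on $t$. In a free nilpotent group, every element of the rational Mal'cev completion has a positive power in the group \cite[Ch.~II]{Ra}. So for some fixed integer $e\ge1$, the element $\exp(e\Psi(t))$ is a fixed word in these loops. The required family is $(t,s,u)\mapsto\exp(e\Psi(t))\,\gamma_{s,u}$.
\end{proof}

\subsection{End of the Proof}

Take $\delta$ so small that $e^{-\theta n}$ is negligible compared with each power $\ell^C$ that occurs.

Complete the submersion $\gamma\mapsto0\cdot\gamma$ to a chart of $G$ at the identity. In the map of Lemma~\ref{l.degree}, replace the component $0\cdot\gamma$ by the endpoint of the true path. By Lemma~\ref{l.compare} this changes the map by $O(e^{-\theta n})$, so the degree survives. Hence
\begin{equation}\label{e.cover}
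\text{every point with $|y|\le\ell^C$ is reached from $x$ by a bounded number of legs of level $n$.}
\end{equation}
In particular, Lemma~\ref{l.compare} applies at all these points.

Part (1) of Theorem~\ref{t.local} follows, on taking $\delta$ much smaller than $\eps$. For the first inclusion, apply \eqref{e.cover} at an admissible time in $[n,(1+\eps/2)n]$. For the second, apply Lemma~\ref{l.compare} at an admissible time in $[(1-\eps)n,(1-\eps/2)n]$. At that time, legs of level $n$ have increments at most $\ell$.

For part (2), put $\ell_1=\ell^{C_3}$ with $C_3$ large. Let $\mathbf m$ be the Lebesgue measure of $Z$ in the unit cube of the $y$ coordinates. Let $g$ be smooth and supported in $|y|\le\ell_1$, and let $X\in\fg$ satisfy $|X|\le\ell_1$. We claim that
\begin{equation}\label{e.inv}
\Big|\int_Z\big(g(y\exp X)-g(y)\big)\,dy\Big|\le e^{-\theta n}\|g\|_{C^1}\mathbf m .
\end{equation}
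From any point $(s,u)$ of size $O(\ell_1)$ there is a model path with product exactly $\exp X$. To build it, return to $0$ with product $\gamma_{s,u}^{-1}$, and then realize $\gamma_{s,u}\exp X$ by Lemma~\ref{l.degree}.

Take a partition of unity $\{\chi_a\}$ of $(s,u)$-space at scale $\tau=e^{-\theta_1n}$. For each relevant $a$, choose such a path from a point in the support of $\chi_a$, and let $h_a$ be the true map with its increments. If the starting point moves within the support, the product changes by $O(\tau^{\theta_0/2})$, by Lemma~\ref{l.controls}(1), and its image under $\pi$ does not change. Put $g_a(y)=\chi_a(\pi(y)-\pi(\exp X))\,g(y)$, so that $\sum g_a=g$. By Lemma~\ref{l.compare},
$$g_a(h_ay)=\chi_a(\pi y)\,g(y\exp X)+O\big(\tau^{\theta_0/2}\chi_a(\pi y)+\tau^{-1}e^{-\theta n}\big)\|g\|_{C^1}.$$
The map $h_a$ preserves $Z$ mod $0$, because it is a nonsingular composition of slides along the strong leaves. Its Jacobian, and the normalized density of $m$ in the coordinates $y$, are $1+O(e^{-\theta n})$. Integrate over $Z$ and sum over the $O(\tau^{-d})$ indices. For small $\theta_1$ this gives \eqref{e.inv}.

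Now take $X=e^{-\theta n/2}\hat X_j$ in \eqref{e.inv} and divide by $e^{-\theta n/2}$. With a smaller $\theta$, we get $|\int_Z\hat X_jg\,dy|\le e^{-\theta n}\|g\|_{C^2}\mathbf m$. Write $\partial_i=\sum c_{ij}\hat X_j$. All these fields are divergence free, so $\partial_ig=\sum\hat X_j(c_{ij}g)$. The same estimate therefore holds for $\partial_ig$.

A smooth function with integral zero, supported in a cube, is the divergence of a field supported in that cube. For a cube of size $\ell_1$, the $C^2$ norm increases by a factor at most $\ell^{-C}$. If $g$ is only Lipschitz and $\int g\,dm=0$, first mollify it at scale $e^{-\theta_2n}$, with $\theta_2$ small, and correct its Lebesgue integral by an exponentially small multiple of a bump. We obtain
$$\Big|\int_Zg\,dm\Big|\le e^{-\theta n}\|g\|_n\,m(Z\cap B_n(x))$$
for every such $g$ supported in $|y|\le\ell_1/2$.

Finally, for arbitrary large $n$, apply this at an admissible time in $[(1-\eps)n,(1-\eps/2)n]$, with $\delta$ much smaller than $\eps$. The box $B_n(x)$ lies in the required region, and Lipschitz constants change by at most $e^{C\eps n}$. Since $\theta$ is independent of $\delta$ and $\eps$, part (2) follows. \qed

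\end{document}
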